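\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\PP{\mathbb P}
\newcommand\Fq{\mathbb F_q}
\newcommand\Qbar{\overline{\Q}}
\newcommand\Qlb{\overline{\Q}_\ell}
\newcommand\G{\Gamma}
\newcommand\eps{\varepsilon}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\Spin{\mathit{Spin}}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\rk{rk}

\title[Monodromy groups of geometric representations]
{On the monodromy groups of geometric $\ell$-adic representations of
$\Gal(\Qbar/\Q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11F80 (Primary); 14D05, 14J27 (Secondary)}

\begin{document}
\begin{abstract}
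The Fontaine--Mazur conjecture imposes two conditions on a connected
reductive group which is the Zariski closure of the image of a geometric
$\ell$-adic representation of $\Gal(\Qbar/\Q)$. We prove that they are
sufficient, for every $\ell$ and every isogeny type, if the group has no
factor of type $C_2$, $C_3$, $E_6$ or $E_7$. In particular $SL_n$
($n\ge3$), $Sp_{2m}$ ($m\ge4$) and $\Spin_n$ ($n\ge6$) all occur. The
representations are found in the parabolic cohomology of twisted elliptic
surfaces. Unipotent local monodromy is used to control both their images
and the obstruction to lifting them to a simply connected group.
\end{abstract}
\maketitle

\section{Introduction}

Let $\G=\Gal(\Qbar/\Q)$, let $\ell$ be a prime, and let $G$ be a connected
reductive group over $\Qlb$, which we identify with its group of points. A
continuous homomorphism
\[
\rho\colon\G\to G
\]
is \emph{geometric} if it is unramified at almost all primes and de Rham at
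$\ell$. Fontaine and Mazur \cite{FM} conjecture that the semisimple geometric
representations are those which come from pure motives. We say that $G$
\emph{occurs} if some geometric $\rho$ has Zariski-dense image. The problem
of deciding which groups occur was posed by Tang \cite[Question~2]{T1}. It
is an $\ell$-adic form of Serre's question about motivic Galois groups
\cite[\S8]{S1}.

Without the word ``geometric'' the answer is known for large $\ell$: by
\cite{T1}, a representation with dense image exists if and only if the
centre of $G$ has dimension at most one. Among geometric examples, abelian
varieties give $GSp_{2m}$, and van Geemen and Top \cite{GT} found
representations of dimension three which are not self-dual. Rigid local
systems give $G_2$, $F_4$ and $E_8$ \cite{DR,Yu,GLY}. Deformation theory and
automorphy lifting give many more groups, among them some of type $E_7$,
some spin groups, and disconnected groups of type $E_6$
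\cite{P1,FKP,T2,BCE}. However, the geometric representations produced by
these last methods are \emph{odd}: the fixed space of complex conjugation in
the derived Lie algebra has the dimension of the flag variety. A connected
group often contains no such involution. This is the case for $SL_n$
($n\ge3$), for $Sp_{2m}$, and for most spin groups. The representations of
\cite{T1,LM} which are not odd are not known to be geometric.

We prove that, apart from four simple types, the only obstructions come from
$GL_1$ and $PGL_2$.

\begin{thm}\label{main}
Let $\ell$ be any prime and $G$ a connected reductive group over $\Qlb$.
Consider the conditions:
\begin{itemize}
\item[(i)] the centre of $G$ has dimension at most one;
\item[(ii)] there is an element $c\in G$ with $c^2=1$ whose image under every
surjection $G\to PGL_2$ is nontrivial.
\end{itemize}
If (i) and (ii) hold, and $G$ has no simple factor of type $C_2$, $C_3$,
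$E_6$ or $E_7$, then $G$ occurs. Conversely, any $G$ which occurs satisfies
(i), and also satisfies (ii) if the Fontaine--Mazur conjecture holds for
two-dimensional representations of $\G$.
\end{thm}

The existence statement is unconditional. Condition (ii) is empty if there
is no factor of type $A_1$, so we obtain an unconditional classification.

\begin{cor}
A connected reductive group with no simple factor of type $A_1$, $C_2$,
$C_3$, $E_6$ or $E_7$ occurs if and only if its centre has dimension at most
one.
\end{cor}

It is well known that $SL_2$ should not occur (see \cite{T1}). Condition (ii)
says more than that $SL_2$ is not a quotient of $G$: it also fails for the
quotient of $SL_2^3$ by the group of signs with product $1$.

The families we use are quadratic twists of a fixed sheaf on a curve, as in
Katz \cite{K2}. Such families were applied to the inverse Galois problem for
orthogonal groups by Zywina \cite{Zy}. For $SL_n$ we introduce a quartic
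character, following \cite{GT}. For $Sp_{2m}$ we use a quaternionic symmetry
(compare \cite{ALLL}). For spin groups there is an obstruction in a Brauer
group. We make it constant in a family, as Mestre \cite{Me} did for the
double covers of alternating groups, but with unipotent monodromy in place
of ramification of odd order. Since our families have good reduction outside
$2$, the constant is then determined by a Hodge number and by complex
conjugation.

The four excluded types are not settled here. The case of $Sp_4$ seems to be
of a different nature from those we treat. In a motive over $\Q$ with this
group, complex conjugation would give each $H^{p,-p}$ ($p\ne0$) a
nondegenerate alternating form. The Hodge numbers would thus be
$(2,0,\dots,0,2)$, and Griffiths transversality would prevent the motive
from moving in a family.

\section{Group-theoretic part}

We begin by reducing Theorem~\ref{main} to a statement about one simply
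connected group at a time. Write $\chi_a$ for the quadratic character
obtained by adjoining $\sqrt a$ to a field. Put $\eps=\chi_{-1}$, and define
$e\colon\G\to\{0,1\}$ by $\eps=(-1)^e$. We use $i$ for a square root of $-1$
both in $\Qbar$ and in $\Qlb$.

Let $z$ be a central element of an algebraic group $H$ over $\Qlb$. A
\emph{$z$-representation} is a continuous map $r\colon\G\to H$ such that
\[
r(\alpha)r(\beta)=z^{e(\alpha)e(\beta)}\,r(\alpha\beta)
\qquad(\alpha,\beta\in\G).
\]
The same definition applies to any profinite group mapping to $\G$. The
restriction of $r$ to $\ker\eps$ is a homomorphism, and we call $r$
geometric if this restriction is. If $y$ is central, then $y^er$ is a
$zy^2$-representation.

Now let $H$ be simply connected and almost simple. We call $(H,z)$
\emph{good} if there are a smooth rational variety $B$ over $\Q$ and a
continuous homomorphism $\pi_1(B)\to H^{\mathrm{ad}}$ such that
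$\pi_1(B_{\Qbar})$ has dense image, and such that the specialisation at
every point of $B(\Q)$ lifts to a geometric $z$-representation in $H$. This
property depends only on $z$ modulo squares of central elements, and is
preserved by automorphisms of $H$.

\begin{thm}\label{good}
If $H$ is not of type $A_1$, $C_2$, $C_3$, $E_6$ or $E_7$, then $(H,z)$ is
good for every central $z$.
\end{thm}

For $G_2$, $F_4$ and $E_8$ the centre is trivial and this is known. Yun
\cite{Yu} constructs $G_2$- and $E_8$-local systems on
$\PP^1_\Q-\{0,1,\infty\}$ with dense geometric monodromy and motivic fibres.
For $F_4$, \cite[Theorem~1.3]{GLY} gives three rational quasi-unipotent
classes, of dimensions $28$, $28$ and $48$, whose triples with product $1$
form a single orbit and generate dense subgroups. The resulting local system
is cohomologically rigid, hence integral \cite{KP}, and it descends to $\Q$
by rigidity. Its fibres are geometric by Petrov's theorem \cite{Pe} that a
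geometrically irreducible local system has geometric fibres up to a constant
twist. The classical groups are treated in \S4.

\begin{proof}[Proof that Theorem~\ref{good} implies Theorem~\ref{main}]
Let $\tilde G=T\times SL_2^m\times\prod H_j\to G$ be a central isogeny, where
$T$ is a torus and the $H_j$ are as in Theorem~\ref{good}. Lift $c$ to
$\tilde G$ and let $z$ be the square of the lift. Then $z$ lies in the kernel
of the isogeny. Its component in each $SL_2$ is $-1$, being the square of a
noncentral element. So it suffices to find a geometric $z$-representation in
$\tilde G$ under which $\ker\eps$ has dense image.

If $T\ne1$ then $T=\mathbb G_m$, and we take the cyclotomic character times
$y^e$, where $y^2$ is the component of $z$ in $T$.

For $\prod H_j$, take the product of the families given by
Theorem~\ref{good}. The image of its fundamental group is a compact
$\ell$-adic Lie group. By Serre's form of Hilbert irreducibility
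\cite[\S10.6]{S2}, some rational specialisation has the same image. We use
its lift.

For $SL_2^m$, choose distinct odd primes $p_1,\dots,p_m$ different from
$\ell$. The space $S_3(\Gamma_0(4p_j),\eps)$ has dimension $p_j-1$, while
$S_3(\Gamma_1(4))=0$. So it contains a newform, which is special at $p_j$. A
Tate twist $\rho_j$ of the associated representation has determinant $\eps$.
It is unramified outside $2\ell p_j$, and inertia at $p_j$ acts nontrivially
and unipotently \cite{Ca}. The form therefore has no complex multiplication,
and $\rho_j(\ker\eps)$ is dense in $SL_2$ \cite{Ri}. Each $i^e\rho_j$ is a
geometric $(-1)$-representation in $SL_2$. The closure of the image of
$\ker\eps$ under their product maps onto each factor, and meets each factor
in a group containing a nontrivial unipotent element. So it is $SL_2^m$.

The Lie algebras of the three parts of $\tilde G$ have no common factor, so
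the product of the three maps has the required density.

Conversely, suppose that $\rho\colon\G\to G$ is geometric with dense image.
A geometric character of $\G$ is a power of the cyclotomic character times a
character of finite order, and this gives (i). The composite of $\rho$ with
a surjection onto $PGL_2$ lifts to $GL_2$, by Tate's theorem. It has a de
Rham lift locally at $\ell$ \cite[Corollary~3.2.12]{P2}. Since every
character of $\Z_\ell^*$ is a character of $\G$, a twist of the global lift
is geometric (see \cite{Co}). By \cite[Conjecture~3c]{FM} it comes from a
modular form up to twist, and so complex conjugation is not scalar. Thus the
image of complex conjugation under $\rho$ satisfies (ii).
\end{proof}

\section{Geometric part}

Our families depend on the following data, all defined over $\Q$: a smooth
projective curve $X$ of genus zero; a finite set $S$ of closed points, with
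complement $U$; an elliptic curve $\pi\colon E\to U$ with nonconstant
$j$-invariant; a geometrically irreducible $\Qlb$-local system $\sigma$ on
$U$ with finite monodromy; and a divisor $D$ of degree $d\ge1$ supported on
$S$. The local system $\cF=R^1\pi_*\Qlb\otimes\sigma$ is geometrically
irreducible, because the monodromy of the first factor is dense in $SL_2$.

Regard $L=H^0(X,\mathcal O(D))$ as an affine space of dimension $d+1$. Let
$B\subset L$ be the set of $f$ for which $\operatorname{div}f+D$ consists of
$d$ distinct points of $U$. Over $\Qbar$ its complement is the union of the
discriminant and of one hyperplane $L_s$ for each $s\in S(\Qbar)$. For
$f\in B$ put $\cG_f=\cF\otimes\chi_f$, and
\[
V_f=H^1(X_{\Qbar},j_*\cG_f)(1),
\]
where $j$ is the inclusion of the open set on which $\cG_f$ is defined. These
are the fibres of a local system $V$ on $B$, pure of weight $0$ \cite{De}.
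Let $\delta_s$ be the codimension of the inertia invariants of $\cG_f$ at
$s$, which is independent of $f$. By the Euler--Poincar\'e formula the rank
of $V$ is
\begin{equation}\label{rank}
n=\sum_{s\in S(\Qbar)}\delta_s+(d-2)\rk\cF .
\end{equation}

Let $E_f$ be the quadratic twist of $E$ by $f$. Then $V_f(-1)$ is a
subquotient of $H^2$ of the elliptic surface defined by $E_f$ over a cover of
$X$ which trivialises $\sigma$. In particular $V_f$ is geometric for
$f\in B(\Q)$. If $\sigma$ has a perfect symmetric (respectively alternating)
pairing with values in a character $\nu$ of $\G$, then so does $V$, by
Poincar\'e duality.

Over $\Qbar$, choose a coordinate $x$ with $\infty\in S$. Then $L$ consists
of the functions $f_0P$, where $f_0$ is fixed and $P$ runs over the
polynomials of degree at most $d$. By a \emph{pencil} we mean a line
$f=f_0P_1\cdot(x-w)$ with parameter $w$, where $P_1$ is a general polynomial
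of degree $d-1$.

\begin{lem}\label{local}
(i) The restriction of $V$ to a pencil is irreducible.

(ii) Let $I$ denote inertia along $L_s$ or at $s$, and let $\chi$ be its
character of order two. Then $V/V^I\simeq(\cG_f/\cG_f^I)\otimes\chi$.

(iii) If $d\ge2$, the monodromy of $V$ around the discriminant is unipotent
and nontrivial.
\end{lem}

\begin{proof}
On a pencil, $V$ is the middle convolution of $\cF\otimes\chi_{f_0P_1}$ with
the quadratic Kummer sheaf. The middle convolution of an irreducible local
system of rank at least two is irreducible, and at each finite point the
quotient by the inertia invariants is multiplied by $\chi$
\cite[2.8.5, 3.3.3, 3.3.6]{K1}. This gives (i), and also (ii), as we may take
$\infty\ne s$. Applied at a root of $P_1$, it shows that the monodromy in
(iii) is nontrivial. At a general point of the discriminant the curve
$y^2=f$ acquires a node, above a point where $\cF$ is lisse. Hence that
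monodromy is unipotent by the Picard--Lefschetz formula.
\end{proof}

Let $M$ be the Zariski closure of the geometric monodromy group of $V$. Its
identity component $M^0$ is semisimple \cite{De}. We compute it by the fourth
moment method of Larsen and Katz \cite{K3,K4}.

\begin{prop}\label{big}
Suppose that $d\ge2$. Then $M^0$ is $SO(V)$ if $\sigma$ is geometrically
orthogonal, $Sp(V)$ if $\sigma$ is geometrically symplectic, and $SL(V)$ if
$\sigma$ is not geometrically self-dual.
\end{prop}

\begin{proof}
Let $m$ be the dimension of the $M$-invariants in
$V\otimes V\otimes V^*\otimes V^*$. It suffices to show that $m=3$ in the
first two cases and $m=2$ in the third. For then $\mathfrak{so}(V)$,
$\mathfrak{sp}(V)$ or $\mathfrak{sl}(V)$ is an irreducible $M$-module, and it
contains the Lie algebra of $M$, which is nonzero by Lemma~\ref{local}(iii).

Reduction modulo a large prime does not change $m$. So we work over large
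finite fields $\Fq$ of that characteristic, and embed $\Qlb$ in $\mathbb C$.
For $x\in U(\Fq)$, let $q^{1/2}a(x)$ be the trace of Frobenius on
$\cF\otimes\chi_{f_0}$. By Deligne's theorem $a$ is bounded, and
\[
\sum a(x)=O(q^{1/2}),\qquad \sum|a(x)|^2=q+O(q^{1/2}),\qquad
\Bigl|\sum a(x)^2\Bigr|=bq+O(q^{1/2}),
\]
where $b=1$ in the self-dual cases and $b=0$ otherwise. With $\chi$ now the
quadratic character of $\Fq$, put
\[
T(P)=-q^{-1/2}\sum_{x\in U(\Fq)}a(x)\chi(P(x))\qquad(\deg P\le d).
\]
This is bounded uniformly in $P$ and $q$, because $\cF$ is irreducible of
rank at least two. If $f_0P\in B$, it differs from the trace of Frobenius on
$V_{f_0P}$ by $O(q^{-1/2})$. Hence $m$ is the upper limit, as $q\to\infty$,
of the mean of $|T(P)|^4$ over all $P$. That mean is
\[
q^{-2}\sum_{x_1,\dots,x_4}a(x_1)a(x_2)\overline{a(x_3)a(x_4)}\,
\mu(x_1,\dots,x_4),
\]
where $\mu$ is the mean of $\chi(P(x_1)\cdots P(x_4))$.

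The values of $P$ at any three points are independent. So if the $x_j$ are
not distinct, then $\mu=1+O(q^{-1})$ when they are equal in pairs, and
$\mu=0$ otherwise. These terms contribute $2+b+o(1)$.

If the $x_j$ are distinct and $d\ge3$, then $\mu=0$. If $d=2$, the four
values are subject to the single relation $\sum\lambda_jP(x_j)=0$, where
$\lambda_j=\prod_{k\ne j}(x_j-x_k)^{-1}$. Since $\prod\lambda_j$ is a square,
\[
\mu=q^{-3}\sum_{y_1+\dots+y_4=0}\chi(y_1y_2y_3y_4)=(q-1)/q^2,
\]
independently of the $x_j$. By inclusion--exclusion, the sum of
$a(x_1)a(x_2)\overline{a(x_3)a(x_4)}$ over distinct quadruples is $O(q^2)$.
So these terms contribute $O(q^{-1})$, and $m=2+b$.
\end{proof}

For linear and spin groups we need good reduction outside $2$. Consider the
elliptic curves
\[
E(t)\colon v^2=u(u-1)(u-t),\qquad E'(t)\colon v^2=u(u^2+2u+t).
\]
Their fibres at $t=0,1,\infty$ have Kodaira types $I_2,I_2,I_2^*$ and
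$I_2,I_1,III^*$ respectively. We impose two conditions on the data.
\begin{itemize}
\item[(H1)] $X$ extends to a smooth proper curve over $\Z[1/2]$, and $S$ to a
finite \'etale subscheme. On the complement, $\sigma$ is a lisse character
of order dividing $4$, and $E$ is $E(t)$ or $E'(t)$, where $t$ and $1-t$ are
units. In the case of $E'(t)$, the local monodromy of $\sigma$ at each pole
of $t$ has order $4$.
\item[(H2)] At each point of $S$, the local monodromy either is nontrivial
and unipotent on $\cG_f$, or has $-1$ as its only eigenvalue on
$\cG_f/\cG_f^I$.
\end{itemize}
Let $S_0\subset S$ be the locus of the first alternative in (H2). Under (H1)
we regard $S_0$, $L$ and $B$ as schemes over $\Z[1/2]$. In our examples each
component of $S_0$ is the spectrum of $\Z[1/2]$, $\Z[1/2,i]$ or
$\Z[1/2,\sqrt{-2}]$. So we may choose a generator $\gamma$ of
$\mathcal O(D)|_{S_0}$. We write $N$ for the norm from $S_0$.

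\begin{lem}\label{red}
Assume (H1) and (H2).

(i) The monodromy of $V$ around $L_s$ is a reflection for $s\in S_0$. Around
every other component of $L-B$ it is unipotent.

(ii) Let $p$ be odd, $F/\Q_p$ finite and unramified, and
$f\in B(\mathcal O_F)$. Then $V_f$ is unramified if $p\ne\ell$, and
crystalline if $p=\ell$.

(iii) We have $\det V=\theta_\gamma\cdot\chi_{N(f/\gamma)}$, where
$\theta_\gamma$ is a character of $\G$ of finite order, unramified at all odd
primes.
\end{lem}

\begin{proof}
Part (i) follows from Lemma~\ref{local}.

In (ii) we may replace $F$ by an unramified extension. The cover $X'\to X$
defined by $\sigma$ is tame and branched within $S$, so $X'$ is smooth over
$\mathcal O_F$. The bad fibres of $E_f$ over $X'$ lie along disjoint
sections. Near such a section, each of $t$, $1-t$ and $f$ is a unit times a
power of a local equation. In the case of $E'(t)$, the poles of $t$ have
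order divisible by $4$. Hence the Kodaira type along the section is $I_k$ or
$I_k^*$ for some $k\ge0$, and is the same in both characteristics. The
blow-ups which resolve the Weierstrass model can thus be made along sections
over $\mathcal O_F$. So the elliptic surface has a smooth proper model, which
proves (ii).

By (i), the character $\det V\cdot\chi_{N(f/\gamma)}$ is unramified on the
affine space $L_\Q$, so it comes from $\G$. It is geometric of weight $0$,
hence of finite order. By (ii) it is unramified or crystalline at each odd
prime, and a crystalline character of finite order is unramified.
\end{proof}

\section{Number-theoretic part}

We now choose the data for each classical group. Propositions~\ref{sl},
\ref{sp} and \ref{spin} complete the proof of Theorem~\ref{good}.

\begin{prop}\label{sl}
If $n\ge3$, then $(SL_n,z)$ is good for every central $z$.
\end{prop}

\begin{proof}
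Take $X=\PP^1$. The map $\tan\phi\mapsto x=\tan4\phi$ is a cyclic quartic
cover of $X$ defined over $\Q$. Over $\Z[1/2]$ it is branched only at
$x=\pm i$, where it is totally ramified. Let $\sigma$ be a faithful character
of its group; it is not geometrically self-dual. Take $E=E'(t)$, with $t$ and
$D$ as follows.
\begin{center}
\begin{tabular}{llll}
$t$&$S-\{\pm i\}$&$D$&$n$\\ \hline
$1/(1+x^2)$&$0,\infty$&$d(0)$, $d$ odd&$2d+1$\\
$1/(1+x^2)$&$0,\infty$&$d(\infty)$, $d$ even&$2d$\\
$2/(1+x^2)$&$\pm1,\infty$&$d(\infty)$, $d$ even&$2d+1$\\
$(x^2+x)/(1+x^2)$&$0,\pm1,\infty$&$d(\infty)$, $d$ even&$2d+2$
\end{tabular}
\end{center}
At $\pm i$ the local monodromy of $\cG_f$ has eigenvalues $1,-1$. At the other
points of $S$ it is unipotent, except at $0$ in the first row, where it is
the negative of a unipotent element. So (H1) and (H2) hold, and \eqref{rank}
gives the last column. Every $n\ge3$ appears.

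If $n\ge4$ then $d\ge2$, and $M^0=SL_n$ by Proposition~\ref{big}. If $n=3$,
Lemma~\ref{local} shows that the monodromy group of a pencil is irreducible,
and is generated by transvections at $\pm i$ and a unipotent element at $0$.
Its closure is therefore connected, and is not $SO_3$. So it is $SL_3$.

A character of $\G$ of finite order which is unramified at odd primes is a
character of $\Z_2^*$. It has $2$-power order, and if it is even then it has
$n$-th roots of finite order for all $n$. If $n$ is odd,
Lemma~\ref{red}(iii) shows that $\det V_f$ has $2$-power order. So a twist of
$V_f$ by a character of finite order takes values in $SL_n$. As every central
element is a square, this suffices.

If $n$ is even, $S_0$ consists of two or four rational points. Let
$f_1,f_2,\dots$ be the values of $f/\gamma$ at these points. Since $d\ge2$,
the ratios $f_1/f_2$ and (if present) $f_3/f_4$ belong to a system of
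birational coordinates on $L$. So the equations $f_1/f_2=\pm w_1^2$,
$f_3/f_4=w_2^2$ define two rational varieties, finite over $B$. On them
$\det V$ is $\theta_\gamma$ and $\theta_\gamma\eps$. One of these characters
is $\theta^n$, with $\theta$ of finite order, and the other is
$\theta^n\eps$. In the first case $\theta^{-1}V_f$ takes values in $SL_n$. In
the second, choose $y$ with $y^n=-1$. Then $y^e\theta^{-1}V_f$ is a
$y^2$-representation in $SL_n$, and $y^2$ is not a square in $\mu_n$.
\end{proof}

\begin{prop}\label{sp}
If $n\ge6$ is even, then $(Sp_n,1)$ and $(Sp_n,-1)$ are good.
\end{prop}

\begin{proof}
Let $a=2$ or $-1$, and put $g=x^2+a$ and $h=2x^2+a$. The cubic
$Y^3-3hY-2xh$ has discriminant $108gh^2$, and is an Eisenstein polynomial at
the roots of $h$. Its splitting field is an $S_3$-cover of $X=\PP^1$, with
inertia of order $2$ at the roots of $g$ and of order $3$ at those of $h$.
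It is unramified elsewhere, including at $\infty$, where $Y/x$ specialises to
a root of the separable polynomial $Y^3-6Y-4$.

Let $\tau$ be the irreducible representation of $S_3$ of dimension two. Then
$(\tau\otimes\chi_a)\oplus\chi_{3g}$ maps the absolute Galois group of
$\Q(x)$ to $SO_3=PGL_2$. The obstruction to lifting it to $SL_2$ is its
second Stiefel--Whitney class. We have $w_2(\tau)=0$, as one sees on a Sylow
$2$-subgroup. So in $\Br\Q(x)$ the obstruction is
\[
(a,a)+(a,3g)+(3g,3g)=(a,-1)+(3g,-a)=(a,-1)+(3,-a),
\]
because $g$ is a norm from $\Q(x,\sqrt{-a})$. This is $0$ for $a=2$, and
$(-1,-1)=\eps\cup\eps$ for $a=-1$. Hence there is a lift $\sigma$ to $GL_2$
with finite image and with determinant $\nu=1$ or $\nu=\eps$ respectively. It
is geometrically irreducible.

After twisting by the quadratic character of a polynomial, we may assume that
$\sigma$ is unramified at the finite points where $gh\ne0$, and that its
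local monodromy at the roots of $h$ has eigenvalues $\omega,\omega^2$, the
primitive cube roots of unity. At the roots of $g$ the eigenvalues are
$\pm i$. The monodromy at $\infty$ is $\pm1$, and we may assume it is $1$.
For $a=-1$, twist by $\chi_{x-1}$ if necessary. For $a=2$ it is automatic.
Indeed $\sigma$ is then lisse along the real line, and complex conjugation at
a real base point acts as a scalar, since $\nu=1$. So the boundary of a large
upper half-disc and its complex conjugate have the same monodromy, and these
two loops differ by a loop around $\infty$.

For $E$ we take a curve with one of the $j$-invariants below. By a quadratic
twist we give it type $III$ at the roots of $g$, the indicated type at the
roots of $h$, and semistable reduction at all other finite points. The type
at $\infty$ is then determined, because the Euler number is divisible by
$12$. Let $S$ consist of $\infty$ and the points of bad reduction, and let
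$D=d(\infty)$.
\begin{center}
\begin{tabular}{llllll}
$j/1728$&$h=0$&finite poles of $j$&$\infty$&$d$&$n$\\ \hline
$h^2/a^2$&$IV$&none&$I_4^*$&$1$&$6$\\
$-h/a$&$IV^*$&none&$I_2$&$1$&$8$\\
$-h/a$&$IV^*$&none&$I_2$&even&$4d+2$\\
$h/(h-3g)$&$IV^*$&$I_1,I_1$&$I_0$&even&$4d+4$\\
$-h/a$&$II$&none&$I_2$&even&$4d+6$\\
$h/(h-3g)$&$II$&$I_1,I_1$&$I_0$&even&$4d+8$
\end{tabular}
\end{center}
The local monodromy of $\cG_f$ has eigenvalues $1,1,-1,-1$ at the roots of
$g$. At the roots of $h$ they are $1,1,\omega,\omega^2$ for types $IV$ and
$IV^*$, and the negatives of these for type $II$. At a pole of $j$ we have
$\delta_s=2$ or $4$, according as $E_f$ is multiplicative or additive. This
gives the last column, in which every even $n\ge6$ appears.

The representation $V_f$ is symplectic with multiplier $\nu$. If $\nu=\eps$,
then $i^eV_f$ is a $(-1)$-representation in $Sp_n$. It remains to see that
$M^0=Sp_n$. For $n\ge10$ this is Proposition~\ref{big}.

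Let $n=6$ or $8$, and let $M_1$ be the closure of the monodromy group of a
pencil. By Lemma~\ref{local} it is irreducible. It is generated by two
unipotent elements $A$ with $\rk(A-1)=2$, which lie in $M_1^0$, and two
semisimple elements $A'$ with eigenvalues $-\omega,-\omega^2,1,\dots,1$. If
$A'$ permuted $k>1$ of the $M_1^0$-isotypic components cyclically, its
eigenvalues would include a coset of $\mu_k$, which they do not. So there is
only one component. Write $V=W_1\otimes W_2$, with $M_1^0$ irreducible on
$W_1$ and trivial on $W_2$; then $A'=A_1\otimes A_2$. The rank of $A-1$ shows
that $\dim W_2\le2$. Suppose that $\dim W_2=2$. Since $A'$ has a simple
eigenvalue, $A_2$ is not scalar. Then every eigenvalue of $A'$ has
multiplicity at most $n/2<n-2$, a contradiction. So $M_1^0$ is irreducible.
The proper connected irreducible subgroups of $Sp_6$ and $Sp_8$ are the
principal $SL_2$ and the tensor products $SL_2\otimes SO_3$ and
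$SL_2\otimes SL_2\otimes SL_2$. In their Lie algebras every nonzero nilpotent
element has rank at least $3$. Hence $M_1^0=Sp_n$.
\end{proof}

This includes $Sp_6$. So Theorem~\ref{good}, and with it Theorem~\ref{main}
and its Corollary, hold also when factors of type $C_3$ are present, and the
only types which remain open are $C_2$, $E_6$ and $E_7$.

For spin groups we use the following form of a theorem of Wintenberger
\cite{Wi}.

\begin{lem}\label{wint}
Let $F/\Q_\ell$ be finite, and let $\rho\colon\Gal(\overline F/F)\to SO_n$ be
de Rham. Suppose that its Hodge--Tate weights, for each embedding of $F$, lie
in $\{-1,0,1\}$, and that $1$ has even multiplicity. Then any lift of $\rho$
to $\Spin_n$ is de Rham. If $\rho$ is crystalline, such a lift exists.
\end{lem}

\begin{proof}
A de Rham (or crystalline) representation has a de Rham (or crystalline) lift
through any surjection whose kernel is a central torus; see \cite{Co} and
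\cite[Corollary~3.2.12]{P2}. Take such a lift to $\mathit{GSpin}_n$. The
hypothesis says that the Hodge--Tate cocharacters of $\rho$ lift to
$\Spin_n$. So the multiplier of the lift has even Hodge--Tate weights. It is
therefore the square of a crystalline character on an open subgroup, and on
the whole group in the crystalline case. Twisting gives a de Rham lift to
$\Spin_n$ on that subgroup. Finally, any two lifts to $\Spin_n$ agree on an
open subgroup.
\end{proof}

\begin{prop}\label{spin}
If $n\ge7$, then $(\Spin_n,z)$ is good for every central $z$.
\end{prop}

\begin{proof}
We take $E=E(t)$, and use two kinds of data. When $z$ maps to $1$ in $SO_n$,
take $X=\PP^1$ and $\sigma=1$. When $n$ is even and $z$ maps to $-1$, take for
$X$ the conic $x_0^2+x_1^2+x_2^2=0$. Let $P_0,P_1,P_2,P_3$ be its points of
degree two defined by $x_0=0$, $x_1=0$, $x_2=0$ and $x_1=x_0$. Since
$-1=(x_1/x_0)^2+(x_2/x_0)^2$, adjoining $i$ and $\sqrt{-1+ix_1/x_0}$ to
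$\Q(X)$ gives a cyclic quartic extension. Over $\Z[1/2]$ it is ramified only
along $P_0$, with index two, because the line $x_0=ix_1$ is tangent to $X$.
Let $\sigma$ be a faithful character of its group, so that $\sigma^2=\eps$.

In the table, the first eight rows refer to $\PP^1$ and the last four to the
conic. In each row $S=t^{-1}\{0,1,\infty\}$.
\begin{center}
\begin{tabular}{lllll}
$n$&$t$&$D$&$S_0$&$p_g$\\ \hline
7&$x^2$&$3(0)$&$\pm1,\infty$&2\\
8&$x^2$&$4(0)$&$0,\pm1,\infty$&2\\
9&$x$&$5(\infty)$&$0,1,\infty$&2\\
10&$x^4$&$(1)+(-1)+(i)+(-i)-2(0)$&$0,\infty$&4\\
11&$x^4$&$(0)+(i)+(-i)$&$\pm1,\infty$&4\\
12&$x^4$&$2(0)+(i)+(-i)$&$0,\pm1,\infty$&4\\
13&$x^4$&$5(0)$&$\pm1,\pm i,\infty$&4\\
14&$x^2$&$5(0)+(\infty)$&$\pm1$&4\\ \hline
10&$-x_1^2/x_0^2$&$P_1$&$P_2$&4\\
12&$-x_1^2/x_0^2$&$2P_0$&$P_1,P_2$&4\\
14&$x_1/x_0$&$P_0+P_1$&$P_3$&4\\
16&$x_1/x_0$&$3P_0$&$P_1,P_3$&4
\end{tabular}
\end{center}
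Over $\Q(i)$, the sheaf $\cG_f$ is the cohomology of a quadratic twist of
$E$. This twist has fibres of type $I_k$ over $S_0$, of type $I_k^*$ over
$S-S_0$, and of type $I_0^*$ at $d$ further points. So (H1) and (H2) hold,
and \eqref{rank} gives the first column. The last column is the geometric
genus of the elliptic surface, found from the fact that its Euler number is
$12(p_g+1)$. Adding $4(0)$ or $2P_0$ to $D$ increases $n$ by $8$ and $p_g$ by
$2$. We thus obtain every $n\ge7$ on $\PP^1$, and every even $n\ge10$ on the
conic. In all cases
\[
d\ge2,\qquad \deg S_0\le d+1,\qquad p_g\text{ is even}.
\]
So $M^0=SO_n$. The Hodge--Tate weights of $V_f$ are $-1,0,1$, and $1$ has
multiplicity $p_g$, so Lemma~\ref{wint} applies.

\smallskip\noindent\emph{The base.}
Let $L_\gamma$ be the scheme of pairs $(f,w)$, where $f\in L$ and $w$ is a
function on $S_0$, such that $f|_{S_0}=\gamma w^2$. As $\deg S_0\le d+1$, the
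restriction map from $L$ to the sections over $S_0$ is surjective. Hence
$L_\gamma$ is an affine space over $\Z[1/2]$, finite over $L$. Let $B_\gamma$
be the inverse image of $B$, and let $\rho$ be the representation of
$\pi_1(B_{\gamma,\Q})$ on $V$. By Lemma~\ref{red}(i), its monodromy around
every component of $L_\gamma-B_\gamma$ is unipotent. Put $\rho'=\rho$ for
$\PP^1$, and $\rho'=i^e\rho$ for the conic. Then $\rho'$ takes values in
$O_n$. By Lemma~\ref{red}(iii), $\det\rho'$ is one of the characters
$\chi_{\pm1}$, $\chi_{\pm2}$ of $\G$, and multiplying $\gamma$ by a unit $u$
multiplies it by $\chi_{Nu}$.

\smallskip\noindent\emph{The real place.}
Let $c$ be complex conjugation at a real point of $B_\gamma$. Suppose first
that $X=\PP^1$, and apply the Lefschetz formula to $c$, whose fixed locus is
$X(\mathbb R)$. Its trace on $H^1$ of a real elliptic curve is zero, and the
stalk of $j_*\cG_f$ at an additive fibre vanishes. So the trace of $\rho(c)$
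is a sum of signs, one for each real point of $S_0$. Each sign can be
reversed by changing the sign of $\gamma$ at that point. If $n$ is odd there
are three such points. We replace $\rho'$ by $\rho'\cdot\det\rho'$, and can
then arrange that the trace of $\rho'(c)$ has absolute value $1$ or $3$. If
$n\equiv0\pmod4$ there are four, and we can obtain the traces $0$ and $4$. If
$n\equiv2\pmod4$ there are two, and we can obtain the traces $\pm2$. In each
case $\rho'(c)$ lies in $SO_n$, and the multiplicity $k$ of its eigenvalue
$-1$ can be given either of two values which differ by $2$. A lift of
$\rho'(c)$ to $\Spin_n$ has square $(-1)^{k/2}$. We choose the signs so that
this square is $z$.

On the conic, $\rho(c)$ is an involution with multiplier $-1$. Its
eigenspaces are isotropic of dimension $n/2$, so $\rho'(c)\in SO_n$ and
$\rho'(c)^2=-1$. We may assume that $z$ is the square of a lift of
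$\rho'(c)$. Indeed, the two central elements above $-1$ differ by a square if
$n\equiv2\pmod 4$, and are exchanged by an automorphism if $4$ divides $n$.

In either case $\det\rho'$ is now even, so it is $1$ or $\chi_2$. If it is
$\chi_2$, multiply $\gamma$ on one component of $S_0$ by $2$, $1+i$ or
$\sqrt{-2}$. This changes no sign at a real point, and makes $\det\rho'=1$.

\smallskip\noindent\emph{The obstruction.}
Choose a continuous map $r$ into $\Spin_n$ lifting $\rho'$. The equation
\[
r(\alpha)r(\beta)=o(\alpha,\beta)\,z^{e(\alpha)e(\beta)}\,r(\alpha\beta)
\]
defines a cocycle $o$ with values in $\{\pm1\}$, and hence a class in
$\Br(B_{\gamma,\Q})$. Its value at a point vanishes if and only if the
specialisation of $\rho'$ there lifts to a $z$-representation.

The decomposition group at the generic point of a boundary divisor is a
semidirect product $I\rtimes\Delta$, where $I=\widehat\Z(1)$ and $\Delta$ is
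the Galois group of the residue field. On $I$ the map $\rho'$ is unipotent,
so it has a unique unipotent lift $r_I$. By uniqueness,
$r(\beta)r_I(\alpha)r(\beta)^{-1}=r_I(\beta\alpha\beta^{-1})$ for
$\alpha\in I$ and $\beta\in\Delta$. The cocycle of the lift
$\alpha\beta\mapsto r_I(\alpha)r(\beta)$ is therefore inflated from $\Delta$.
So the class of $o$ has no residue along any divisor of the affine space
$L_{\gamma,\Q}$, and consequently it comes from a class $o_0\in\Br(\Q)[2]$.

The real invariant of $o_0$ vanishes, by our choice of signs and of $z$. Let
$p$ be odd. The fibre of $B_\gamma$ at $p$ is dense in an affine space. So
$B_\gamma$ has an $\mathcal O_F$-point for some unramified $F/\Q_p$ of odd
degree, and we specialise at that point. Since $\eps$ is unramified at $p$
and $H^2(\widehat\Z,\langle z\rangle)=0$, there is an unramified
$z$-representation $\kappa$ of $\Gal(\overline F/F)$ with values in
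$\langle z\rangle$. Let $\bar\kappa$ be its image in $SO_n$. Then
$\bar\kappa^{-1}\rho'$ is a homomorphism to $SO_n$, and is an unramified
twist of $V_f$. By Lemma~\ref{red}(ii) it is unramified or crystalline. So it
lifts to $\Spin_n$, by lifting Frobenius in the first case and by
Lemma~\ref{wint} in the second. The product of this lift with $\kappa$ is a
$z$-representation lifting $\rho'$. Thus $o_0$ vanishes over $F$, and hence
over $\Q_p$, as the degree is odd. By the reciprocity law it also vanishes at
$2$, and so $o_0=0$.

It follows that every rational specialisation of $\rho'$ lifts to a
$z$-representation. On $\ker\eps$ the lift is de Rham, by Lemma~\ref{wint}.
It maps almost every inertia group both into $\{\pm1\}$ and into a fixed
torsion-free open subgroup of its image, so it is unramified almost
everywhere. Hence $(\Spin_n,z)$ is good.

The only case not covered by the table is that of $n=8$ with $z$ above $-1$.
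It follows from the second row, because triality permutes the nontrivial
central elements of $\Spin_8$ transitively.
\end{proof}

\end{document}
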